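# Sharp logarithmic stability for the Calderón problem with partial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caro, Dos Santos Ferreira and Ruiz proved a double logarithmic stability estimate for potentials in $L^\infty\cap H^\sigma$, $0<\sigma<1/2$, when Neumann data are measured near the front face of a domain in $\mathbb R^n$, $n\ge3$. We prove the estimate $\|q_1-q_2\|_{L^2}\le C|\log\varepsilon|^{-\sigma}$, where $\varepsilon$ is the error in the data. The front face may be replaced by any open set that meets every boundary component. The exponent $\sigma$ is optimal, even for real potentials and full data.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$, $n\ge3$, be a bounded open set with smooth boundary $X$ and outer unit normal $\nu$. Potentials on $\Omega$ are extended by zero to $\mathbb R^n$. When $0$ is not a Dirichlet eigenvalue of $-\Delta+q$, let $\Lambda_q:H^{1/2}(X)\to H^{-1/2}(X)$ be the Dirichlet-to-Neumann map. Operator norms are taken between these spaces.

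### Known results

For $x_0$ outside the convex hull of $\overline\Omega$, the front and back faces are
$$F(x_0)=\{x\in X:(x-x_0)\cdot\nu\le0\},\qquad B(x_0)=\{x\in X:(x-x_0)\cdot\nu\ge0\}.$$
Extending work of Bukhgeim and Uhlmann [4], Kenig, Sjöstrand and Uhlmann [13] showed that inputs near $B(x_0)$ and measurements near $F(x_0)$ determine $q$.

Caro, Dos Santos Ferreira and Ruiz [6] proved stability with unrestricted inputs. Suppose that $\chi=1$ near $F(x_0)$, $0<\sigma<1/2$, and $\|q_j\|_{L^\infty}+\|q_j\|_{H^\sigma}\le M$. Their main theorem is
$$\|q_1-q_2\|_{L^2}\le C\big|\log|\log\varepsilon|\big|^{-\frac{2\sigma}{3+3\sigma}},\qquad \varepsilon=\|\chi(\Lambda_{q_1}-\Lambda_{q_2})\|.\tag{1.1}$$
Other double logarithmic estimates appear in [5, 7, 11].

With full data, the modulus has a single logarithm [1, 15], and this is necessary [14]. With partial data, a single logarithm was known under extra hypotheses, notably when the inaccessible boundary is flat or spherical [12], or when the coefficients agree near the boundary [2, 17]. To my knowledge the double logarithm in (1.1) has not been removed. Baers and Rüland [3] recorded in 2026 that it was unknown whether it is necessary.

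A recent preprint of OpenAI [16] proves uniqueness for smooth metrics and conductivities with inputs and measurements on one arbitrary patch. That theorem uses less data than we do, but it is qualitative and assumes smooth coefficients.

### New results

We make the following standing assumptions.

- $\Gamma\subset X$ is open and meets every connected component of $X$, and $\chi_\Gamma\in C^\infty(X)$ equals $1$ on $\Gamma$. If $X$ is connected, $\Gamma$ is any nonempty open set.
- $q_1,q_2$ are real or complex potentials with $\|q_j\|_{L^\infty}\le M$, and $0$ is not a Dirichlet eigenvalue of $P_j=-\Delta+q_j$.

We write
$$q=q_1-q_2,\qquad D=\Lambda_{q_1}-\Lambda_{q_2},\qquad \varepsilon=\|\chi_\Gamma D\|.$$

**Theorem 1.** *Let $0<\sigma<1/2$. There is $C=C(\Omega,\Gamma,M,\sigma)$ such that, if $\varepsilon\le1/2$,*
$$\|q_1-q_2\|_{H^{-\sigma}(\mathbb R^n)}\le C|\log\varepsilon|^{-\sigma}.$$
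*If also $\|q_j\|_{H^\sigma(\mathbb R^n)}\le M$ for $j=1,2$, then*
$$\|q_1-q_2\|_{L^2(\Omega)}\le C|\log\varepsilon|^{-\sigma}.\tag{1.2}$$

In particular, $\varepsilon=0$ implies $q_1=q_2$ for bounded potentials. The constant does not depend on the distance from $0$ to the Dirichlet spectra.

Both $F(x_0)$ and $B(x_0)$ meet every component $Y$ of $X$, because $\int_Y (x-x_0)\cdot\nu\,|x-x_0|^{-n}\,dS=0$ by the divergence theorem. Hence (1.2) holds under the hypotheses of (1.1). The next corollary covers the smaller data set of [13].

**Corollary 2.** *Let $\Gamma_D,\Gamma_N$ be open sets that cover $X$ and each meet every component of $X$. Let $\chi_D,\chi_N\in C^\infty(X)$ equal $1$ on $\Gamma_D,\Gamma_N$ respectively. Then Theorem 1 holds with $\varepsilon$ replaced by $\|\chi_ND\chi_D\|$, with constants depending on these sets.*

*Proof.* By connectedness, $\Gamma_D\cap\Gamma_N$ meets every component. Choose $\Gamma$ and $\chi_\Gamma$ with $\operatorname{supp}\chi_\Gamma\subset\Gamma_D\cap\Gamma_N$. Take a smooth partition $1=a+b$ with $\operatorname{supp}a\subset\Gamma_D$ and $\operatorname{supp}b\subset\Gamma_N$. Then $\chi_\Gamma Da=\chi_\Gamma(\chi_ND\chi_D)a$. Since $D$ is symmetric, $\chi_\Gamma Db$ is the transpose of $b(\chi_ND\chi_D)\chi_\Gamma$. Thus $\|\chi_\Gamma D\|\le C\|\chi_ND\chi_D\|$. ∎

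The modulus in (1.2) is optimal up to the constant.

**Theorem 3.** *Let $0<\sigma<1/2$ and $M>0$. There is $c>0$ such that for every small $\epsilon>0$ there are real $q_\pm\in C_c^\infty(\Omega)$, with $-\Delta+q_\pm$ coercive and $\|q_\pm\|_{L^\infty}+\|q_\pm\|_{H^\sigma}\le M$, for which*
$$\|\Lambda_{q_+}-\Lambda_{q_-}\|\le\epsilon,\qquad \|q_+-q_-\|_{L^2}\ge c|\log\epsilon|^{-\sigma}.$$

The main step toward Theorem 1 shows that small partial data force the full operator $D$ to be almost local. We write $|\cdot|_s$ for the norm of $H^s(X)$ and $\langle\cdot,\cdot\rangle$ for the bilinear pairing on $X$.

**Theorem 4.** *There are $c,C>0$, depending only on $\Omega,\Gamma,M$, with the following property. If $\tau\ge C$ and $\varepsilon\le e^{-\tau}$, then*
$$|\langle Df,g\rangle|\le e^{-c\tau d}\,|f|_{1/2}|g|_{1/2}\qquad\text{whenever}\quad d=\operatorname{dist}(\operatorname{supp}f,\operatorname{supp}g)\ge C\frac{\log\tau}{\tau}.$$

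We do not treat inputs and measurements confined to the same small patch, nor the sharp exponent for $\sigma\ge1/2$.

### Method

Given boundary data $f$, we add controls on $\Gamma$ that make the solution exponentially small near the boundary, away from the control region and from $\operatorname{supp}f$. This is a form of quantitative Runge approximation, as in [17]. The controls are exponentially large. Nevertheless, a telescoping sum shows that the difference of the solutions for $q_1$ and $q_2$ stays polynomially bounded in a thin collar. Unique continuation along that collar gives Theorem 4 at fixed distances (Section 3). A local version of the argument halves the distance with a summable loss in the decay rate (Section 4).

Once $D$ is almost local, complex geometrical optics solutions [18] can be used in every direction (Section 5). This avoids the analytic continuation that produces the second logarithm in [6].

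The telescoping step is in the spirit of Bernstein's approximation theorem and of the cross theorems for separately harmonic functions [19], which are also used in [16]. Unique continuation along a collar, for coefficients that agree there, is used in [2, 8].

### Conventions

Since $D$ is a direct sum over the components of $\Omega$, we assume that $\Omega$ is connected. In Sections 2–5, $\tau$ is large and $\varepsilon\le e^{-\tau}$. For functions, $\|\cdot\|$ is the $L^2(\Omega)$ norm. The notation
$$A\preceq B\quad\text{means}\quad A\le\tau^mB,$$
where $m$ depends only on $\Omega,\Gamma,M$ and on choices declared fixed. We often use that multiplication by $a$ has norm at most $C\|a\|_{C^1}$ on $H^{\pm1/2}(X)$.

By the symmetry of $D$,
$$|\langle Df,g\rangle|\le e^{-\tau}|f|_{1/2}|g|_{1/2}\quad\text{if $f$ or $g$ is supported in }\Gamma.\tag{1.3}$$
We also use Alessandrini's identity: if $u_j\in H^1(\Omega)$ and $P_ju_j=0$, then
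$$\langle D(u_1|_X),u_2|_X\rangle=\int_\Omega qu_1u_2.\tag{1.4}$$

## 2. Carleman estimates and controlled solutions

The tools in this section are standard in substance [4, 9]. We prove them with the uniformity that we need.

Call a smooth real function $\varphi$ *admissible* on a compact set $Z\subset\overline\Omega$ if there is a smooth $\kappa>0$ such that, on $Z$,
$$\nabla\varphi\ne0,\qquad\varphi''>-\kappa\,\mathrm{Id},\qquad\varphi''(\nabla\varphi,\nabla\varphi)>3\kappa|\nabla\varphi|^2.$$
This condition is open in $C^2$. It is preserved by adding constants and by multiplying by positive constants. If $\Psi$ has no critical point in $Z$, then $e^{\lambda\Psi}$ is admissible for large $\lambda$, with $\kappa=C\lambda e^{\lambda\Psi}$.

**Lemma 5.** *Let $w\in H^2(\Omega)\cap H^1_0(\Omega)$ be supported in $Z$. Let $\chi\in C^\infty(X)$ equal $1$ at the points of $Z\cap X$ where $\partial_\nu\varphi>0$. Assume one of the following.*

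*(a) $\varphi$ is affine and $|\nabla\varphi|=1$.*

*(b) $\varphi$ is admissible on $Z$.*

*(c) $\varphi$ is a quadratic polynomial, admissible on $Z$ with a constant $\kappa\in[1,k/32]$, and $1/2\le|\nabla\varphi|\le2$ on $Z$.*

*Put $N=k+\sup_Z|\Delta\varphi|+\|\chi\|_{C^1}$. Then, for $k\ge k_0$ and $j=1,2$,*
$$\|e^{k\varphi}w\|_{H^2}\le CN^4\big(\|e^{k\varphi}P_jw\|+|\chi e^{k\varphi}\partial_\nu w|_{-1/2}\big).\tag{2.1}$$
*The constants $C$ and $k_0\ge100$ depend only on $\Omega,M$ in cases (a) and (c), and also on $\varphi,Z$ in case (b).*

*Proof.* Put $z=e^{k\varphi}w$, $S=\Delta+k^2|\nabla\varphi|^2$ and $A=2\nabla\varphi\cdot\nabla+\Delta\varphi$. Then $e^{k\varphi}\Delta w=Sz-kAz$. Since $z|_X=0$, integration by parts gives
$$\begin{aligned}\|e^{k\varphi}\Delta w\|^2+2k\int_X\partial_\nu\varphi\,|\partial_\nu z|^2
={}&\|Sz\|^2+k^2\|Az\|^2-k\int\Delta^2\varphi\,|z|^2\\
&+4k\int\big(\varphi''(\nabla z,\nabla\bar z)+k^2\varphi''(\nabla\varphi,\nabla\varphi)|z|^2\big).\end{aligned}\tag{2.2}$$
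We claim that the right side is at least $c(k^2\|z\|^2+\|\nabla z\|^2)$.

In case (a), this follows from the Poincaré inequality $\|z\|\le C\|Az\|$ and from $\|\nabla z\|^2\le k^2\|z\|^2+\|Sz\|\|z\|$.

In the other cases, use the identity
$$\int\kappa\big(k^2|\nabla\varphi|^2|z|^2-|\nabla z|^2\big)=\operatorname{Re}\int\kappa\bar zSz-\frac12\int\Delta\kappa\,|z|^2$$
and the inequality $8k|\int\kappa\bar zSz|\le\|Sz\|^2+16k^2\|\kappa z\|^2$. By admissibility, the right side of (2.2) is at least
$$4k\int\kappa\big(|\nabla z|^2+k^2|\nabla\varphi|^2|z|^2\big)-\int\big(16k^2\kappa^2+4k\Delta\kappa+k\Delta^2\varphi\big)|z|^2.$$
This proves the claim for large $k$ in case (b). In case (c), the expression is at least $4k\kappa\|\nabla z\|^2+\frac12k^3\kappa\|z\|^2$.

Absorbing the potential for $k\ge k_0$, we obtain
$$k\|z\|+\|\nabla z\|\le C\big(\|e^{k\varphi}P_jw\|+k^{1/2}|\chi\partial_\nu z|_0\big).\tag{2.3}$$
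By the equation for $z$ and elliptic regularity, $\|z\|_{H^2}$ is at most $CN$ times the right side of (2.3). Finally,
$$|\chi\partial_\nu z|_0^2\le|\chi\partial_\nu z|_{1/2}\,|\chi\partial_\nu z|_{-1/2}\le CN\|z\|_{H^2}|\chi\partial_\nu z|_{-1/2}.$$
Young's inequality gives (2.1). ∎

**Lemma 6.** *Suppose that Lemma 5 applies with $Z=\overline\Omega$. For each $f\in H^{1/2}(X)$ there is $v\in H^1(\Omega)$ with $P_jv=0$ and $v|_X=f+g$, where $\operatorname{supp}g\subset\operatorname{supp}\chi$ and*
$$\|e^{-k\varphi}v\|+|e^{-k\varphi}g|_{1/2}\le CN^5|e^{-k\varphi}f|_{-1/2}.$$

*Proof.* For $w\in H^2\cap H_0^1$ we have $|\langle\partial_\nu w,f\rangle|\le C\|e^{k\varphi}w\|_{H^2}|e^{-k\varphi}f|_{-1/2}$. By (2.1) and the Hahn–Banach theorem, there are $v\in L^2$ and $g=\chi g_0$, with $g_0\in H^{1/2}$, that obey the stated bound and satisfy
$$\int vP_jw=-\langle\partial_\nu w,f+g\rangle\qquad\text{for all }w\in H^2\cap H^1_0.$$
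The $H^1$ solution with trace $f+g$ satisfies the same identity. It equals $v$ because $P_j:H^2\cap H^1_0\to L^2$ is onto. ∎

**Lemma 7.** *Let $\psi\in C^\infty(X)$ be real and let $\Gamma_0\subset X$ be open and nonempty. There are $\lambda\ge1$ and a function $\varphi$, admissible on $\overline\Omega$, such that $\varphi=e^{\lambda\psi}-1$ and $\partial_\nu\varphi<0$ on $X\setminus\Gamma_0$.*

*Proof.* Extend $\psi$ to a smooth $\Psi$ on $\mathbb R^n$ with $\partial_\nu\Psi=-1$ on $X$. After a Morse perturbation inside $\Omega$, it has finitely many critical points in $\Omega$. Take a small ball $U$ centred on $\Gamma_0$ that contains no critical point and satisfies $U\cap X\subset\Gamma_0$.

Since $\Omega\cup U$ is connected, a diffeomorphism $\Theta$ compactly supported in $\Omega\cup U$ moves these critical points into $U\setminus\overline\Omega$. Take $\varphi=\exp(\lambda\Psi\circ\Theta^{-1})-1$ with $\lambda$ large. ∎

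Apply these lemmas with a fixed weight from Lemma 7, a fixed $k$, and $\chi$ supported in $\Gamma$. This has two consequences.

First, given $f_1,f_2$, there are solutions of $P_jv_j=0$ with traces $f_j+g_j$, where $\operatorname{supp}g_j\subset\Gamma$ and $\|v_j\|+|g_j|_{1/2}\le C|f_j|_{-1/2}$. By (1.3) and (1.4),
$$|\langle Df_1,f_2\rangle|\le C|f_1|_{-1/2}|f_2|_{-1/2}+Ce^{-\tau}|f_1|_{1/2}|f_2|_{1/2}.\tag{2.4}$$

Second, suppose $P_1v=0$. Put $Wv=v-v'$, where $P_2v'=0$ and $v'$ has the same trace as $v$. Then $Wv\in H^2\cap H_0^1$ and
$$P_2Wv=-qv,\qquad\partial_\nu Wv=D(v|_X),\qquad\|Wv\|_{H^2}\le C\big(\|v\|+|v|_{1/2}\big).\tag{2.5}$$
The last bound follows from (2.1) and (1.3).

## 3. Decay at a fixed distance from the diagonal

**Proposition 8.** *For each fixed $r>0$ there is $c>0$ such that, for large $\tau$,*
$$|\langle Df,f'\rangle|\le e^{-c\tau}|f|_{1/2}|f'|_{1/2}\qquad\text{if }\operatorname{dist}(\operatorname{supp}f,\operatorname{supp}f')\ge r.$$

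*Proof.* By a fixed partition of unity, we may assume that $f,f'$ are supported in fixed disjoint closed geodesic discs $I,I'\subset X$. We take the discs so small that $\Gamma\setminus(I\cup I')$ meets every component of $X$. Normalize $|f|_{1/2}=|f'|_{1/2}=1$. All weights and cutoffs in this proof are fixed.

Choose a small closed disc $I_0\subset\Gamma\setminus(I\cup I')$. Choose slightly larger open discs $U\supset I$ and $U_0\supset I_0$, with $\overline U,\overline U_0,I'$ disjoint, and put $Y=X\setminus(\overline U\cup\overline U_0)$. Since $\dim X\ge2$, removing these discs disconnects no component of $X$. We can therefore arrange that every component of $Y$ meets $\Gamma$.

Take a Morse function $\psi$ on $X$ that is positive on $U\cup U_0$ and negative on $Y$. After composing with a diffeomorphism compactly supported in $Y$, all its critical points in $Y$ lie in $\Gamma$. After multiplying by a constant, $\psi\le-4$ on $I'$.

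*Step 1: controlled solutions.* Apply Lemma 7 to $\psi$, with $\Gamma_0$ compactly contained in the interior of $I_0$. The resulting weight $\varphi_1$ is positive on $I$ and at most $-1/2$ on $\{\psi\le-1\}$. Put
$$C_1=1+\sup_\Omega|\varphi_1|,\qquad K=\lfloor\tau/(4C_1)\rfloor.$$
Let $k_0$ be a sufficiently large fixed integer. For integers $k_0\le k\le K$, Lemma 6 gives solutions of $P_1v_k=0$ with traces $f+g_k$, where $\operatorname{supp}g_k\subset I_0$ and
$$\|e^{-k\varphi_1}v_k\|+|e^{-k\varphi_1}g_k|_{1/2}\preceq1.\tag{3.1}$$
Put $w_k=Wv_k$, so that $\partial_\nu w_k=Df+Dg_k$. By (2.5) and (1.3),
$$\|w_k\|_{H^2}\preceq e^{C_1k},\qquad|Dg_k|_{-1/2}\preceq e^{C_1k-\tau}.\tag{3.2}$$

*Step 2: telescoping.* Let $\rho=\operatorname{dist}(\cdot,X)$, which is smooth on a collar $\{\rho\le2\rho_0\}$ in $\overline\Omega$. Fix $\lambda$ so that $e^{-\lambda\rho}$ is admissible there, and put
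$$\varphi_2=\varphi_1+L_1(1-e^{-\lambda\rho}).$$
For large $L_1$, the weight $-\varphi_2$ is admissible on the collar, by openness of the condition. We may also assume that $\varphi_2\ge C_1$ where $\rho\ge\rho_0$.

Let $\eta$ be a cutoff supported in the collar and equal to $1$ on $\{\rho\le\rho_0\}$. For $k_0<k\le K$, apply (2.1) for $P_2$ to $\eta(w_k-w_{k-1})$, with weight $-\varphi_2$ and $\chi=1$. There are three terms on the right.

- The source $-\eta q(v_k-v_{k-1})$ contributes $\preceq1$, by (3.1) and $\varphi_2\ge\varphi_1$.
- The commutator with $\eta$ contributes $\preceq1$, by (3.2) and $\varphi_2\ge C_1$ on its support.
- In the normal derivative, $Df$ cancels and $D(g_k-g_{k-1})$ remains. This contributes $\preceq e^{2C_1k-\tau}\le1$.

Hence $\|w_k-w_{k-1}\|_{H^1(V)}\preceq1$ on $V=\{x\in\Omega:\rho<\rho_0,\ \varphi_2<0\}$. Sum over $k$ and use (3.2) for $w_{k_0}$. This gives
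$$\|w_K\|_{H^1(V)}\preceq1.\tag{3.3}$$

*Step 3: continuation along the boundary.* Choose a smooth $b\ge0$ on $X$, supported in $\Gamma$ and positive at the critical points of $\psi$ in $Y$. Extend $\psi$ and $b$ to the collar, constant along normals. Set
$$\Psi=-\psi-b\rho-L_2\rho^2,\qquad Z=\{\rho\le\rho_0,\ \Psi\ge1\}.$$
On $Z$ we have $\psi\le-1$ and $\rho\le CL_2^{-1/2}$. For large $L_2$ it follows that $\rho<\rho_0$ and $\varphi_1\le\varphi_2\le-1/4$ on $Z$. In particular $Z\cap\Omega\subset V$.

The derivative $\partial_\rho\Psi=-b-2L_2\rho$ vanishes only where $\rho=b=0$. At such points of $Z$ we have $d\psi\ne0$. Thus $\Psi$ has no critical point in $Z$, and $\varphi_3=e^{\lambda\Psi}-e^{2\lambda}$ is admissible on $Z$ for some $\lambda\ge1$. Moreover, $\partial_\nu\varphi_3=0$ on $X\setminus\operatorname{supp}b$.

Let $\eta_0$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. Apply (2.1) to $\eta_0(\Psi)w_K$ with weight $\varphi_3$ and parameter $k=c_2\tau$. Take $\chi$ supported in $\Gamma$ and equal to $1$ on $\operatorname{supp}b$.

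The source contributes $\preceq e^{Ck-K/4}$, by (3.1). The commutator is supported where $\varphi_3\le0$, so it contributes $\preceq1$, by (3.3). The boundary term is $\preceq e^{Ck+C_1K-\tau}$, by (1.3) and (3.2). For small fixed $c_2>0$ we conclude that
$$\|e^{k\varphi_3}\eta_0(\Psi)w_K\|_{H^2}\preceq1.$$
On $I'$ we have $\eta_0(\Psi)=1$ and $\varphi_3\ge1$. The trace theorem gives $|\langle\partial_\nu w_K,f'\rangle|\preceq e^{-c_2\tau}$. Since $Df=\partial_\nu w_K-Dg_K$, the proposition follows from (3.2). ∎

## 4. Approaching the diagonal

For $x,y\in X$, let $\mu(x,y)$ be the supremum of $|\langle Df,f'\rangle|$ over $f,f'$ in the unit ball of $H^{1/2}(X)$ supported in $B(x,1/\tau)$ and $B(y,1/\tau)$ respectively. By (2.4), $\mu\le C$. Consider the property
$$\mathrm H(\delta,R):\qquad\mu(x,y)\le e^{-R|x-y|}\quad\text{whenever }|x-y|\ge\delta.$$

If $\ell$ is affine, $|\nabla\ell|=1$ and $0\le k\le\tau$, then
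$$|\langle Dg,g'\rangle|\preceq\Big(\sup_{x\in\operatorname{supp}g,\ y\in\operatorname{supp}g'}\mu(x,y)e^{k|x-y|}\Big)|e^{-k\ell}g|_{1/2}\,|e^{k\ell}g'|_{1/2}.\tag{4.1}$$
To see this, take a partition of unity $\{\chi_i\}$ on $X$ with $O(\tau^{n-1})$ elements, supports of diameter less than $1/\tau$, and $C^1$ norms $O(\tau)$. For $x\in\operatorname{supp}\chi_i\cap\operatorname{supp}g$ we have $|\chi_ig|_{1/2}\le C\tau e^{k\ell(x)}|e^{-k\ell}g|_{1/2}$. The corresponding bound holds for $g'$ with $-\ell$. Summing over all pairs gives (4.1).

Under $\mathrm H(\delta,R)$ with $k\le R$, the supremum in (4.1) is at most $Ce^{k\delta}$. It is at most $1$ if the supports are at least $\delta$ apart.

**Proposition 9.** *There are $\delta_*>0$ and $C_*\ge1$ such that the following holds for large $\tau$. If $\delta\le\delta_*$ and $100/\delta\le R\le\tau$, then $\mathrm H(\delta,R)$ implies $\mathrm H(\delta/2,R')$, where*
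$$R'=(1-C_*\delta^{1/16})R-C_*\delta^{-1}\log\tau.$$

*Proof.* All constants in this proof, including those implicit in $\preceq$, are independent of $\delta$, $R$ and the boundary points. We use only cases (a) and (c) of Lemma 5, always with $N\le C\tau$. Cutoffs are chosen with derivatives of order $i$ bounded by $C\tau^i$. Put
$$\beta=\delta^{1/16},\qquad t=\beta^8=\sqrt\delta,\qquad s=\beta^{15}=\delta/\beta,$$
so that $\delta\ll s\ll t$.

Since $R'\le R$, it suffices to estimate $\mu(p,p')$ for $\delta/2\le|p-p'|\le\delta$. Choose Euclidean coordinates with $p=0$, $\nu(0)=-e_n$ and $p'=(p'_1,0,\dots,0,p'_n)$, where $p_1'\le0$. Write $B_r=B(0,r)$. If $\delta_*$ is small, then in $B_{4t}$
$$x_n\ge-C|x|^2\ \text{ on }\overline\Omega,\qquad|x_n|\le C|x|^2\ \text{ and }\ |\nu+e_n|\le C|x|\ \text{ on }X.\tag{4.2}$$
In particular $p_1'\le-|p'|+C\delta^2$. Let $f,f'$ be as in the definition of $\mu(0,p')$.

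*Step 1: controlled solutions.* Let $\ell=(1-\beta^4)^{1/2}x_1+\beta^2x_n$. On $X\cap B_{4t}$ we have $\partial_\nu\ell=-\beta^2+O(t)<0$. Apply Lemma 6 with weight $\ell$, taking $\chi=0$ on $B_{3t}$ and $\chi=1$ outside $B_{4t}$. Note that $|e^{-k\ell}f|_{1/2}\preceq1$ for $0\le k\le\tau$.

For real $k\in[k_0,R]$ we obtain solutions of $P_1v_k=0$ with traces $f+g_k$, where $g_k=0$ on $X\cap B_{3t}$ and
$$\|e^{-k\ell}v_k\|+|e^{-k\ell}g_k|_{1/2}\preceq1.\tag{4.3}$$
Put $w_k=Wv_k$. By (4.1), $|e^{-k\ell}\partial_\nu w_k|_{-1/2}\preceq e^{k\delta}$. Lemma 5(a), with weight $-\ell$ and $\chi=1$, then gives
$$\|e^{-k\ell}w_k\|_{H^2}\preceq e^{k\delta}.\tag{4.4}$$
Since $t\ge\delta$, (4.1) also gives
$$|\langle Dg_k,h\rangle|\preceq|e^{k\ell}h|_{1/2}\qquad\text{if }\operatorname{supp}h\subset B_{2t}.\tag{4.5}$$

*Step 2: telescoping.* On $Z=\overline\Omega\cap\overline B_{2t}$ define
$$\varphi_2=\ell+\beta\delta+|x|^2+10\beta^{-4}x_n(2t-x_n).$$
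By (4.2), the last term is at least $-C\beta^{-4}t^3=-C\beta^4\delta$. Hence $\varphi_2\ge\ell+|x|^2$ on $Z$. Also,
$$\nabla\varphi_2=\nabla\ell+O(\beta^4),\qquad-\varphi_2''=20\beta^{-4}e_n\otimes e_n-2\,\mathrm{Id}.$$
Therefore $-\varphi_2''(\nabla\varphi_2,\nabla\varphi_2)=18+O(\beta^2)$, and $-\varphi_2$ satisfies Lemma 5(c) with $\kappa=3$.

Let $\eta\in C_c^\infty(B_{2t})$ equal $1$ on $B_t$. For $k_0+1\le k\le R$, apply (2.1) for $P_2$ to $\eta(w_k-w_{k-1})$, with weight $-\varphi_2$ and $\chi=1$. Since $\ell$ is bounded on $\overline\Omega$, replacing $k-1$ by $k$ in the weights of (4.3)–(4.5) costs only a constant.

- The source contributes $\preceq1$, by (4.3) and $\varphi_2\ge\ell$.
- The commutator is supported where $|x|\ge t$, and there $\varphi_2\ge\ell+\delta$. It contributes $\preceq1$, by (4.4).
- The normal derivative is $\eta D(g_k-g_{k-1})$. It contributes $\preceq1$, by (4.5), because $\eta e^{k(\ell-\varphi_2)}$ has $C^1(X)$ norm $O(\tau)$.

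Thus $\|e^{-k\varphi_2}(w_k-w_{k-1})\|_{H^1(\Omega\cap B_t)}\preceq1$. On $B_{2s}$,
$$|\ell-x_1|+|\varphi_2-x_1|\le C\beta\delta.\tag{4.6}$$
Sum over $k=R,R-1,\dots$, and use (4.4) for the remaining term, whose index lies in $[k_0,k_0+1)$. We obtain
$$\|w_R\|_{H^1(V)}\preceq e^{C\beta\delta R},\qquad V=\Omega\cap B_{2s}\cap\{x_1<0\}.\tag{4.7}$$
Near $x_1=0$, this improves the loss $\delta$ in (4.4) to $C\beta\delta$.

*Step 3: interpolation between (4.4) and (4.7).* Define
$$\varphi_3=-x_1+\beta^2x_n+\delta s^{-2}\big(10x_1(x_1+2s)-|x|^2\big).$$
On $\overline V$ we have
$$\varphi_3\le-x_1+2\beta\delta-\delta|x|^2/s^2,\tag{4.8}$$
and
$$\nabla\varphi_3=-e_1+O(\beta),\qquad\varphi_3''=\delta s^{-2}(20e_1\otimes e_1-2\,\mathrm{Id}).$$
So Lemma 5(c) applies with $k=R$ and $\kappa=3\delta s^{-2}=3\beta^2/\delta\in[1,R/32]$. By (4.2), $\partial_\nu\varphi_3=-\beta^2+O(s)<0$ on $X\cap\overline V$. We may therefore take $\chi=0$.

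Let $\eta'\in C_c^\infty(B_{2s}\cap\{x_1<0\})$ equal $1$ on $B_s\cap\{x_1\le-1/\tau\}$. Apply (2.1) to $\eta'w_R$. Each term on the right is $\preceq e^{C\beta\delta R}$, as follows from (4.6) and (4.8).

- For the source, use (4.3) and $\varphi_3+\ell\le C\beta\delta$.
- For the commutator in $|x|\ge s$, use (4.4) and $\varphi_3+\ell+\delta\le C\beta\delta$.
- For the commutator in $-1/\tau\le x_1\le0$, use (4.7) and $\varphi_3\le1/\tau+2\beta\delta$.

Hence $\|e^{R\varphi_3}\eta'w_R\|_{H^2}\preceq e^{C\beta\delta R}$.

Since $1/\tau\le\delta/100$, on $B(p',1/\tau)$ we have $\eta'=1$ and $\varphi_3\ge|p'|-C\beta\delta-1/\tau$. The trace theorem gives
$$|\langle\partial_\nu w_R,f'\rangle|\preceq e^{-R|p'|+C\beta\delta R}.$$
By (4.5) and (4.6), $\langle Dg_R,f'\rangle$ obeys the same bound. Since $Df=\partial_\nu w_R-Dg_R$, we conclude that
$$\mu(0,p')\le\tau^me^{-R|p'|+C\beta\delta R}.$$
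As $\delta\le2|p'|$, this is at most $e^{-R'|p'|}$ if $C_*\ge2\max(C,m)$. ∎

**Proof of Theorem 4.** Fix $\delta_0\le\delta_*$ so small that $\delta_j=2^{-j}\delta_0$ satisfies $C_*\sum_{j\ge0}\delta_j^{1/16}\le1/4$. Proposition 8, with $r=\delta_0/2$, gives $\mathrm H(\delta_0,R_0)$ with $R_0=c_0\tau$ for a fixed $c_0\in(0,1]$.

Put $A=8C_*/c_0$, and let $J$ be the first index with $\delta_J<A\tau^{-1}\log\tau$. Apply Proposition 9 successively for $j=0,\dots,J-1$. The total loss in the rate is at most
$$C_*R_0\sum_{j<J}\delta_j^{1/16}+C_*\log\tau\sum_{j<J}\delta_j^{-1}\le\frac{R_0}4+\frac{2C_*\tau}A=\frac{R_0}2.$$
So each rate $R_j$ lies in $[R_0/2,R_0]$. For $j<J$ we have $R_j\delta_j\ge4C_*\log\tau\ge100$, which justifies every application.

We obtain $\mathrm H(A\tau^{-1}\log\tau,\ c_0\tau/2)$. For $d\ge A\tau^{-1}\log\tau$, (4.1) with $k=0$ now gives
$$|\langle Df,g\rangle|\le\tau^me^{-c_0\tau d/2}|f|_{1/2}|g|_{1/2}.$$
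If $d\ge C\tau^{-1}\log\tau$ with $C$ large, the coefficient is at most $e^{-c_0\tau d/4}$. ∎

## 5. Proof of Theorem 1

Fix $\sigma\in(0,1/2)$. Constants may now depend on $\sigma$. Put $[f]=|f|_0+\tau^{-1/2}|f|_{1/2}$. The trace inequalities and interpolation give
$$[u|_X]\le C\tau^{1/2}\big(\|u\|+\tau^{-1}\|\nabla u\|\big),\qquad[e^{i\xi\cdot x}]\le C\quad(\xi\in\mathbb R^n,\ |\xi|\le\tau).\tag{5.1}$$

**Lemma 10.** *There is $c_\sigma\in(0,1)$ such that, for $\zeta\in\mathbb C^n$ with $|\zeta|\le c_\sigma\tau$,*
$$|\langle D(e^{\zeta\cdot x}f),e^{-\zeta\cdot x}g\rangle|\le C\tau^{-1/2-\sigma}[f][g].$$

*Proof.* Let $\delta=A\tau^{-1}\log\tau$, with $A$ a large constant to be fixed. Take a partition of unity $\{\chi_i\}$ on $X$, adapted to a cubic grid, with supports of diameter at most $\delta$ and $C^1$ norms $O(1/\delta)$. It has $O(\tau^{n-1})$ elements and bounded overlap. Let $d_{ij}$ be the distance between the supports of $\chi_i$ and $\chi_j$. For each $i$, only boundedly many $j$ have $d_{ij}<\delta$. Put
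$$T_{ij}=\langle D(e^{\zeta\cdot x}\chi_if),e^{-\zeta\cdot x}\chi_jg\rangle.$$

If $d_{ij}\ge\delta$, Theorem 4 gives
$$|T_{ij}|\le C\tau^3e^{(5|\zeta|-c\tau)d_{ij}}[f][g].$$
Require $c_\sigma\le c/10$, and fix $A$ so large that these terms sum to at most $C\tau^{-1}[f][g]$.

For the other pairs, let $h$ have support of diameter at most $\delta$. The Sobolev and Hölder inequalities on $X$ give
$$|h|_{-1/2}\le C\|h\|_{L^{2(n-1)/n}(X)}\le C\delta^{1/2}|h|_0.$$
So for $d_{ij}<\delta$, (2.4) yields
$$|T_{ij}|\le Ce^{5|\zeta|\delta}\big(\delta|\chi_if|_0|\chi_jg|_0+\tau^3e^{-\tau}[f][g]\big).$$
By Cauchy–Schwarz, these terms sum to at most $C\tau^{5Ac_\sigma-1}(\log\tau)[f][g]$. Choose $c_\sigma$ with $5Ac_\sigma<1/2-\sigma$. ∎

Set $R=c_\sigma\tau/4$ and $\hat q(\xi)=\int e^{-i\xi\cdot x}q\,dx$. We will prove
$$\|\hat q\|_{L^2(|\xi|\le R)}\le C\tau^{-\sigma}.\tag{5.2}$$
Pointwise bounds on $\hat q$ would lose a power of $R$. We therefore average over the parameters of the solutions, in the spirit of Haberman and Tataru [10].

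*Step 1: the solutions.* Fix a ball $B\supset\overline\Omega$ and $\theta\in S^{n-1}$. Take upper signs for $j=1$ and lower signs for $j=2$.

Apply (2.3) on $B$, with linear weights and compactly supported functions. By duality, $e^{\mp R\theta\cdot x}P_je^{\pm R\theta\cdot x}$ has a linear right inverse on $L^2(B)$ of norm at most $C/R$. Applying it to $-q_ja$, for $a\in L^2(B)$, gives $r$ with
$$(\Delta+R^2\pm2R\theta\cdot\nabla)r=q_j(a+r),\qquad\|r\|_{L^2(B)}\le CR^{-1}\|a\|_{L^2(B)}.$$
Let $T_ja$ be $r$ multiplied by a fixed cutoff in $C_c^\infty(B)$ that equals $1$ near $\overline\Omega$.

Caccioppoli's inequality bounds the $L^2$ norm of $\nabla r$ on the support of the cutoff by $C\|a\|_{L^2(B)}$. Hence $(\Delta+R^2\pm2R\theta\cdot\nabla)T_ja$ obeys the same bound in $L^2(\mathbb R^n)$. The symbol of this operator has imaginary part $\pm2R\theta\cdot\xi$. By Plancherel,
$$\|T_ja\|_\theta\le CR^{-1}\|a\|_{L^2(B)},\tag{5.3}$$
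where
$$\|r\|_\theta=\|r\|_{L^2(\mathbb R^n)}+\|\theta\cdot\nabla r\|_{L^2(\mathbb R^n)}+R^{-1}\|\nabla r\|_{L^2(\mathbb R^n)}.$$

Let $S_\theta=S^{n-1}\cap\theta^\perp$, with its uniform probability measure. For $\omega\in S_\theta$ put $a_\omega=e^{-iR\omega\cdot x}$. Given $\omega_1,\omega_2\in S_\theta$, put $r_j=T_ja_{\omega_j}$. Then $u_j=e^{\pm R\theta\cdot x}(a_{\omega_j}+r_j)$ solves $P_ju_j=0$ in $\Omega$.

Write $S_\theta$ locally as a graph over $\mathbb R^{n-2}$ and apply Plancherel in those $n-2$ variables. This gives
$$\Big\|\int_{S_\theta} b(\omega)a_\omega\,d\omega\Big\|_{L^2(B)}\le CR^{-(n-2)/2}\|b\|_{L^2(S_\theta)}.$$
By (5.3) and duality, every linear functional $\mathcal L$ with $|\mathcal L(r)|\le L\|r\|_\theta$ therefore satisfies
$$\int_{S_\theta}|\mathcal L(T_ja_\omega)|^2\,d\omega\le CL^2R^{-n}.\tag{5.4}$$

*Step 2: the identity.* Define
$$F(\zeta,\xi)=\langle De^{\zeta\cdot x},e^{-\zeta\cdot x}e^{-i\xi\cdot x}\rangle,\qquad Q(f,g)=\langle D(e^{R\theta\cdot x}f),e^{-R\theta\cdot x}g\rangle-\int_\Omega qfg.$$
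Identity (1.4) says that $Q(a_{\omega_1}+r_1,a_{\omega_2}+r_2)=0$. With $\xi=R(\omega_1+\omega_2)$ and $\zeta=R(\theta-i\omega_1)$, this becomes
$$\hat q(\xi)=F(\zeta,\xi)+Q(r_1,a_{\omega_2}+r_2)+Q(a_{\omega_1},r_2).\tag{5.5}$$
Put
$$E_\theta^2=\int_{\mathbb R^n}\frac{|\hat q(\xi)|^2}{1+(\theta\cdot\xi)^2}\,d\xi.$$
Since $\theta\cdot\omega_j=0$, Plancherel gives $|\int qa_{\omega_j}r|\le CE_\theta\|r\|_\theta$. By (5.3), $|\int qr_2r|\le CR^{-1}\|r\|_\theta$. By (5.1) and (5.3), $[r]\le C\tau^{1/2}\|r\|_\theta$ and $[a_{\omega_j}]+[r_2]\le C$. Together with Lemma 10, these bounds give
$$|Q(r,a_{\omega_2}+r_2)|+|Q(a_{\omega_1},r)|\le C(E_\theta+\tau^{-\sigma})\|r\|_\theta.\tag{5.6}$$

Since $n\ge3$, every $\xi$ with $|\xi|\le R$ arises from some $\theta,\omega_1,\omega_2$. Also $E_\theta\le C$. So (5.3), (5.5), (5.6) and Lemma 10 imply
$$|\hat q(\xi)|\le C\tau^{-1/2-\sigma}\qquad(|\xi|\le R).\tag{5.7}$$

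*Step 3: the term $F$.* Let $|\zeta|\le4R$, and let $b\in L^2(\mathbb R^n)$ be supported in $\{|\xi|\le R\}$. By Lemma 10 and (5.1),
$$\Big|\int F(\zeta,\xi)b(\xi)\,d\xi\Big|\le C\tau^{-1/2-\sigma}\big[\hat b|_X\big]\le C\tau^{-\sigma}\|b\|_{L^2}.$$
Hence $\|F(\zeta,\cdot)\|_{L^2(|\xi|\le R)}\le C\tau^{-\sigma}$.

Put $F^*(\xi)=\sup_{|\zeta|\le2R}|F(\zeta,\xi)|$. Since $F$ is entire in $\zeta$, $F^*(\xi)^2$ is at most $C$ times the mean of $|F(\cdot,\xi)|^2$ over $\{|\zeta|\le4R\}$. Therefore
$$\|F^*\|_{L^2(|\xi|\le R)}\le C\tau^{-\sigma}.\tag{5.8}$$

*Step 4: averaging.* Let $G=\max(|\hat q|-F^*,0)$. Apply (5.4) in $\omega_1$ to the second term on the right of (5.5), and in $\omega_2$ to the third. By (5.6),
$$\int_{S_\theta}\int_{S_\theta}G\big(R(\omega_1+\omega_2)\big)^2\,d\omega_1d\omega_2\le CR^{-n}(E_\theta^2+\tau^{-2\sigma}).$$

Now average over $\theta\in S^{n-1}$. The resulting distribution of $\omega_1+\omega_2$ is rotation invariant. We have $|\omega_1+\omega_2|=2\sin(\alpha/2)$, where the angle $\alpha$ between $\omega_1$ and $-\omega_2$ has density $c\sin^{n-3}\alpha$. So on the unit ball the distribution of $y=\omega_1+\omega_2$ has density at least $c|y|^{-2}\ge c$. The average of the left side is thus at least $cR^{-n}\int_{|\xi|\le R}G^2$.

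For the right side, use
$$\int_{S^{n-1}}\frac{d\theta}{1+(\theta\cdot\xi)^2}\le\frac C{1+|\xi|}.$$
Write $\mathcal N=\|\hat q\|_{L^2(|\xi|\le R)}$. Combining these estimates with (5.8), we get
$$\mathcal N\le C\big\|(1+|\xi|)^{-1/2}\hat q\big\|_{L^2}+C\tau^{-\sigma}.$$
Split the norm on the right into the regions $|\xi|\le L$, $L<|\xi|\le R$ and $|\xi|>R$. By (5.7) and $\|q\|\le C$,
$$\mathcal N\le CL^{n/2}\tau^{-1/2-\sigma}+CL^{-1/2}\mathcal N+CR^{-1/2}+C\tau^{-\sigma}.$$
Fix $L$ so large that the second term can be absorbed. This proves (5.2).

*Step 5: conclusion.* The frequencies $|\xi|>R$ contribute at most $CR^{-\sigma}\|q\|_{L^2}$ to $\|q\|_{H^{-\sigma}}$, and at most $CR^{-\sigma}\|q\|_{H^\sigma}$ to $\|q\|_{L^2}$. For small $\varepsilon>0$, both estimates of Theorem 1 follow from (5.2) with $\tau=|\log\varepsilon|$. For $\varepsilon=0$, let $\tau\to\infty$. When $\varepsilon\le1/2$ is bounded below, they follow from the a priori bound. ∎

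## 6. Proof of Theorem 3

We adapt Mandache's complex-valued oscillating example [14]. To keep the potentials real, we compare a potential with a rotated copy of itself.

After a translation, there is a ball $B=B(0,2\rho)$ with $\overline B\subset\Omega$. Let $\vartheta$ be the polar angle in the $(x_1,x_2)$-plane. Choose a real nonzero $b\in C_c^\infty(B(0,\rho)\setminus\{x_1=x_2=0\})$, invariant under rotations of that plane. For an integer $N\ge1$ put
$$q_\pm=\pm N^{-\sigma}b\cos N\vartheta.$$
Fix $b$ small enough. Then $-\Delta+q_\pm$ is coercive uniformly in $N$, and interpolation between $L^2$ and $H^1$ gives $\|q_\pm\|_{L^\infty}+\|q_\pm\|_{H^\sigma}\le M$. Also,
$$\|q_+-q_-\|_{L^2}=\sqrt2\,N^{-\sigma}\|b\|_{L^2}.$$

Let $\Lambda^B$ denote Dirichlet-to-Neumann maps on $B$. Consider the symmetric forms
$$L_\pm(f,g)=\langle(\Lambda^B_{q_\pm}-\Lambda_0^B)f,g\rangle=\int_Bq_\pm u_\pm^fh^g.$$
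Here $u^f_\pm$ solves the Schrödinger equation with trace $f$, and $h^g$ is harmonic with trace $g$.

Decompose $f=\sum_jf_j$, where rotation by $\alpha$ in the $(x_1,x_2)$-plane multiplies $f_j$ by $e^{ij\alpha}$. Let $\Pi$ be the orthogonal projection onto the modes $|j|<N/2$. If $\Pi g=0$, then $g$ contains only spherical harmonics of degree at least $N/2$, so
$$\|h^g\|_{L^2(B(0,\rho))}\le C2^{-N/2}\|g\|_{H^{1/2}}.$$
By symmetry of the forms, for all $f,g$,
$$|L_\pm(f,g)-L_\pm(\Pi f,\Pi g)|\le C2^{-N/2}\|f\|_{H^{1/2}}\|g\|_{H^{1/2}}.$$

Rotation by $\pi/N$ exchanges $q_+$ and $q_-$. Hence
$$L_\mp(f_j,g_l)=e^{i\pi(j+l)/N}L_\pm(f_j,g_l).$$
The two forms therefore agree when $j+l=0$. Applying the relation twice shows that both vanish when $0<|j+l|<N$. Thus $L_+(\Pi f,\Pi g)=L_-(\Pi f,\Pi g)$, and
$$\|\Lambda_{q_+}^B-\Lambda^B_{q_-}\|\le C2^{-N/2}.$$

Finally, let $u_\pm$ be solutions in $\Omega$ for $q_\pm$. Identity (1.4), used on $\Omega$ and on $B$, gives
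$$\langle(\Lambda_{q_+}-\Lambda_{q_-})u_+|_X,u_-|_X\rangle=\langle(\Lambda^B_{q_+}-\Lambda^B_{q_-})u_+|_{\partial B},u_-|_{\partial B}\rangle.$$
Uniform coercivity and the trace theorem imply $\|\Lambda_{q_+}-\Lambda_{q_-}\|\le C2^{-N/2}$. Take the least $N$ with $C2^{-N/2}\le\epsilon$. Then $N\le C'|\log\epsilon|$, which proves the theorem. ∎
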